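\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Gs}{\mathsf G}\newcommand{\Vs}{\mathsf V}\newcommand{\GR}{\mathsf G^\diamond}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\jsc}{sc}\DeclareMathOperator{\dv}{div}

\title{Local formulas for massive Laplacians on isoradial graphs\\ in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using Prym theta functions of unramified double covers, we define massive Laplacians of every odd genus on arbitrary infinite isoradial graphs. We prove a local contour integral formula for their Green functions, with no assumption of periodicity or of bounded angles. Genus $1$ gives the formula of Boutillier, de Tili\`ere and Raschel. We then show that every periodic massive Laplacian on an isoradial graph, whatever its conductances and masses, is gauge equivalent to one of our operators, and so has a local Green function. The associated rooted spanning forests are $Z$-invariant. Finally, we prove that the elliptic weights are the only continuous $Z$-invariant weights that are functions of the rhombus angles alone.
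\end{abstract}

\section{Introduction}

Let $\Gs$ be an infinite isoradial graph with vertex set $\Vs$. Conductances $\rho>0$ and masses $m^2\ge0$ define the \emph{massive Laplacian}
\[
(\Delta f)(x)=d(x)f(x)-\sum_{y\sim x}\rho(xy)f(y),\qquad d(x)=m^2(x)+\sum_{y\sim x}\rho(xy).
\]
Boutillier, de Tili\`ere and Raschel \cite{BdTR} found a one-parameter family $\Delta^{m(k)}$ of such operators, with elliptic weights, whose Green function $G(x,y)$ can be computed from a single path joining $x$ to $y$. In this paper we extend their formula to a family large enough to contain all periodic weights.

The elliptic modulus is replaced by a domain $\Omega$ and a vector $t\in\RR^g/\ZZ^g$, where $g\ge0$. The domain is an annulus $\{r\le|u|\le1\}$ with $2g$ round holes, invariant under $u\mapsto-u$. Its outer circle is denoted $O$ and its central circle $M$. It carries an Abel--Prym map $J$, a theta function $\Theta$, a holomorphic form $\zeta$, and functions $\eps_\alpha$ indexed by $\alpha\in O$; see Section~\ref{sec:prym}.

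The steps of the diamond graph $\GR$ are unit vectors, hence points of $O$. Set $t_{x_0}=t$ at a base vertex, and $t_{v+\alpha}=t_v-J(\alpha)$ along each step $\alpha$. For an edge joining $x$ to $y=x+\alpha+\beta$, put
\begin{equation}\label{eq:rho}
\rho(xy)=\frac{\phi(x)\,\phi(y)}{\Theta(t_{x+\alpha})\,\Theta(t_{x+\beta})\,|\eps_\alpha(\beta)|},
\qquad \phi(x)=\exp\big\langle\log\Theta(J+t_x)\big\rangle,
\end{equation}
where $\langle\cdot\rangle$ is the uniform average over $M$. With the positive masses of Equation~\eqref{eq:mass}, this defines a massive Laplacian $\Delta^{\Omega,t}$. Our first result gives its Green function; see also Theorem~\ref{thm:green}.

\begin{thm}\label{thm:1}
For every infinite isoradial graph, every $(\Omega,t)$ and all $x,y\in\Vs$,
\begin{equation}\label{eq:main}
G^{\Omega,t}(x,y)=\frac{1}{\pi\,\phi(x)\phi(y)}\,\Im\int_{\gamma_{x,y}}\Theta(J(u)+t_x)\,\Theta(J(u)-t_y)\prod_{j=1}^n\eps_{\alpha_j}(u)\;\zeta(u).
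\end{equation}
Here $\alpha_1,\dots,\alpha_n$ are the steps of a path of $\GR$ from $y$ to $x$, and $\gamma_{x,y}$ runs inside $\Omega$ from $\frac{y-x}{|y-x|}$ (any point of $O$ if $x=y$) to $M$. Moreover $0<G^{\Omega,t}(x,y)\le Ce^{-c|x-y|}$, where $c,C>0$ depend only on $\Omega$.
\end{thm}

We point out three features.
\begin{itemize}
\item The formula is \emph{local}: given $\Omega$ and $t_y$, it involves only the steps of one path.
\item For $g=0$ it is the formula of \cite{BdTR}; see Remark~\ref{rem:g0}.
\item The rhombus angles may come arbitrarily close to $0$ and $\pi$. This is excluded in \cite{BdTR}.
\end{itemize}

\paragraph{The case of periodic graphs.}
On a periodic graph the elliptic weights form a small subfamily: their spectral curve has genus $1$, however large the fundamental domain. Our second result says that the new family is complete.

\begin{thm}\label{thm:2}
Let $\Gs$ be a $\ZZ^2$-periodic isoradial graph. Let $\Delta$ have arbitrary periodic conductances $\rho>0$ and periodic masses $m^2\ge0$, not all zero. Then there are a periodic isoradial embedding of $\Gs$, a pair $(\Omega,t)$ and a periodic function $c>0$ such that
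\[
c(x)\,\Delta(x,y)\,c(y)=\Delta^{\Omega,t}(x,y)\qquad\text{for all }x,y\in\Vs.
\]
In particular, the Green function of $\Delta$ is $c(x)c(y)$ times the local expression~\eqref{eq:main}.
\end{thm}

No genericity is assumed: the spectral curve may be singular, and its points at infinity may coincide. It follows that arbitrary weights on a finite piece of an isoradial graph occur in our family, up to gauge (Corollary~\ref{cor:patch}). We also realize every symmetric Harnack curve avoiding the unit torus as a spectral curve (Corollary~\ref{cor:harnack}); genus $1$ is treated in \cite{BdTR}. Periodicity cannot simply be dropped from Theorem~\ref{thm:2}; see Remark~\ref{rem:random}.

\paragraph{$Z$-invariance.}
The operators $\Delta^{\Omega,t}$ solve the Yang--Baxter equations of rooted spanning forests (Proposition~\ref{prop:Z}). For $g\ge1$ their weights depend on the position, through $t_x$. In \cite[\S6.4.3]{BdTR} it is conjectured that the elliptic weights parametrize all solutions. We prove this for weights of the form considered there, that is, for functions of the rhombus half-angles $\theta_e\in(0,\frac\pi2)$.

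\begin{thm}\label{thm:3}
Let $\rho>0$ and $\mu\ge0$ be continuous functions on $(0,\frac\pi2)$. Suppose that the conductances $\rho(\theta_e)$ and masses $m^2(x)=\sum_{e\ni x}\mu(\theta_e)$ are $Z$-invariant. Then they are, up to a common constant factor, those of $\Delta^{m(k)}$ for some $k\in[0,1)$.
\end{thm}

\paragraph{Context.}
The first local formula is Kenyon's \cite{Ken02}, for the critical Laplacian. Our verification that \eqref{eq:main} inverts $\Delta^{\Omega,t}$ follows the scheme of \cite{Ken02,BdTR}. The elliptic Green function is studied further in \cite{BR}.

For bipartite dimers, weights of arbitrary genus are due to Fock \cite{Fock}, and local formulas for the inverse Kasteleyn operator to Boutillier, Cimasoni and de Tili\`ere \cite{BCdT}. A Doob transform relates massive Laplacians to such dimer models \cite{Rey}, but this does not identify the spectral data that give a symmetric operator.

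The closest results on Laplacians concern the \emph{massless} case, where the involution of the spectral curve has two fixed points. Finite-gap operators of this kind are constructed in \cite{DGNS}, and Vasilevskiy \cite{Vas} writes a Green function for them on quad-graphs as a contour integral. George \cite{Geo} expresses generic periodic conductances through Prym theta functions. In the massive case the involution is free. The corresponding theta functions are classical \cite{Fay}, and Grushevsky and Krichever \cite{GrK} use them to solve a discrete Schr\"odinger equation on $\ZZ^2$.

Theorem~\ref{thm:2} relies on Kenyon's theorem that massive spectral curves are Harnack \cite{Ken19}. The idea of locating a divisor on the ovals by deforming the weights comes from Kenyon and Okounkov \cite{KO}. We do not treat sharp asymptotics, the massless limit, or planar graphs that have no isoradial embedding.

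\paragraph{Outline of the paper.}
\begin{itemize}
\item \textbf{Section~\ref{sec:gen}.} Isoradial graphs and the functions attached to $\Omega$.
\item \textbf{Section~\ref{sec:lap}.} The operator $\Delta^{\Omega,t}$ and its exponential functions.
\item \textbf{Section~\ref{sec:green}.} Proof of Theorem~\ref{thm:1}.
\item \textbf{Section~\ref{sec:per}.} Proof of Theorem~\ref{thm:2} and its corollaries.
\item \textbf{Section~\ref{sec:Z}.} $Z$-invariance and proof of Theorem~\ref{thm:3}.
\end{itemize}

\section{Generalities}\label{sec:gen}

\subsection{Isoradial graphs}

An isoradial graph is given by its \emph{diamond graph} $\GR$. This is an edge-to-edge tiling of $\CC$ by non-degenerate unit rhombi, with finitely many rhombi meeting any bounded set. Its vertices split into two classes $\Vs$ and $\Vs^*$, and the edges of $\Gs$ are the diagonals joining vertices of $\Vs$. For $a,b$ in the unit circle $O$, we write $(a,b)$ for the open counterclockwise arc from $a$ to $b$.

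The next lemma is known \cite{Ken02,BdT}. We include a proof that needs no bound on the angles.

\begin{lem}\label{lem:half}
The steps of a shortest path of $\GR$ lie in an open half-circle.
\end{lem}

\begin{proof}
A shortest path does not backtrack, so its steps have arguments $\varphi_1,\dots,\varphi_n$ with $|\varphi_{l+1}-\varphi_l|<\pi$. Suppose that $\varphi_j\le\varphi_i-\pi$ for some $i<j$. Let $R_l$ be the rhombus to the right of the $l$-th step, and let $\varphi_l'\in(\varphi_l-\pi,\varphi_l)$ be the argument of its other side.

If $R_l=R_{l+1}$, then $\varphi_{l+1}=\varphi'_l<\varphi_l$. Going around the other side of this rhombus gives a shortest path in which $\varphi_l$ and $\varphi_{l+1}$ are exchanged. Such a move lowers the number of inversions, and never exchanges two arguments differing by $\pi$ or more. So we may assume that $R_l\ne R_{l+1}$ for all $l$. These two rhombi do not overlap at their common vertex, which gives $\varphi_l'\le\varphi'_{l+1}$. Hence $\varphi_j>\varphi_j'\ge\varphi_i'>\varphi_i-\pi$, a contradiction. The case $\varphi_j\ge\varphi_i+\pi$ is symmetric.
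\end{proof}

Since the faces are parallelograms, the multiset of steps of a path from $v$ to $v'$, after cancelling opposite pairs, does not depend on the path. We denote it $S(v,v')$. By Lemma~\ref{lem:half} it is the multiset of steps of any shortest path. Let $I(v,v')$ be the smallest closed arc containing it; this arc has length less than $\pi$.

\subsection{Circle domains and Prym theta functions}\label{sec:prym}

Let $0<r<1$. Remove from $\{r\le|u|\le1\}$ the interiors of $2g$ disjoint closed discs contained in the open annulus, bounded by circles $\pm A_1,\dots,\pm A_g$. Call the result $\Omega$, and set $M=\{|u|=r\}$. The Schottky double $\Sigma$ of $\Omega$ has genus $2g+1$. The map $u\mapsto-u$ extends to a free holomorphic involution $\sigma$ of $\Sigma$, and $\Sigma/\sigma$ has genus $g+1$.

A meromorphic function or $1$-form on $\Omega$ is \emph{real} if it is real along $\partial\Omega$. It then extends to $\Sigma$ by reflection. A divisor is \emph{standard} if it consists of one point on each of the circles $\pm A_j$.

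\begin{lem}\label{lem:const}
\begin{enumerate}
\item[(a)] A holomorphic function on $\Omega$ without zeros, whose argument modulo $\pi$ is locally constant on $\partial\Omega$, is constant.
\item[(b)] A meromorphic function on $\Sigma$ whose poles are bounded by a standard divisor is constant.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), the argument is single-valued and has zero flux through each circle, so its Dirichlet integral vanishes. In (b), we may assume that the function is real. If it has degree $n\ge1$, each of the $n$ circles carrying a pole is mapped onto $\RR\cup\{\infty\}$. These circles then contain all preimages of real values, which leaves none for $O$.
\end{proof}

\paragraph{The theta function.}
Let $J=(J_1,\dots,J_g)$ be the multivalued holomorphic map on $\Omega$ such that:
\begin{itemize}
\item $\Im J$ is single-valued, constant on each boundary circle, and zero on $O$;
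\item $J$ increases by $\pm e_j$ counterclockwise along $\pm A_j$, and by $0$ along $M$.
\end{itemize}
It exists and is unique up to a real constant. By uniqueness $\Im J$ is odd, so it vanishes on $M$. On $O$ the map $J$ is single-valued, and we fix the constant so that it is odd there. Then $J(-u)\equiv-J(u)$ modulo $\ZZ^g$ on $\Omega$.

The matrix $B_{jl}=\iint_\Omega\nabla\Im J_j\cdot\nabla\Im J_l$ is positive definite, and Green's formula gives $\Im J=\pm\frac12Be_j$ on $\pm A_j$. Set
\[
\Theta(z)=\sum_{n\in\ZZ^g}\exp(-\pi\,n\cdot Bn+2\pi i\,n\cdot z),
\]
with $\Theta=1$ if $g=0$. This function is even and $\ZZ^g$-periodic. It is positive on $\RR^g$, by Poisson summation.

\begin{lem}\label{lem:theta}
For $t\in\RR^g$, the function $\Theta(J+t)$ is holomorphic on $\Omega$ and positive on $O\cup M$, and
\begin{equation}\label{eq:phase}
\Theta(J+t)\in e^{\mp\pi i(\Re J_j+t_j)}\,\RR\qquad\text{on }\pm A_j.
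\end{equation}
Its zero divisor $D_t$ is standard, and $D_t$ determines $t$ modulo $\ZZ^g$.
\end{lem}

\begin{proof}
Completing the square shows that $e^{\pm\pi ix_j}\Theta(x\pm\frac i2Be_j)$ is real for $x\in\RR^g$. It changes sign under $x\mapsto x+e_j$. This gives \eqref{eq:phase}, and a zero on each of the circles $\pm A_j$.

By \eqref{eq:phase}, the argument increases by $\pi$ along each of these circles, oriented as part of $\partial\Omega$, if jumps at zeros are ignored. By the argument principle, the number of interior zeros plus half the number of boundary zeros is $g$. So there are no further zeros.

If $D_t=D_{t'}$, then $\Theta(J+t)/\Theta(J+t')$ is constant by Lemma~\ref{lem:const}(a). The constant is positive, so \eqref{eq:phase} gives $t-t'\in\ZZ^g$.
\end{proof}

\paragraph{The functions $\eps_\alpha$.}
For $v\in O\cup M$, let $N_v$ be the harmonic function on $\Sigma\setminus\{\pm v\}$ that is odd under $\sigma$ and equals $-\log|u-v|+O(1)$ near $v$. By uniqueness it is invariant under reflection, so its normal derivative vanishes on $\partial\Omega$. Green's identity on $\Sigma$ gives
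\begin{equation}\label{eq:sym}
N_v(v')=N_{v'}(v).
\end{equation}
For $\alpha\in O$, the conjugate of $N_\alpha$ is single-valued on $\Omega$ and locally constant on $\partial\Omega\setminus\{\pm\alpha\}$. Normalize it to vanish on $M$. This defines a meromorphic function $\eps_\alpha$ on $\Omega$ with $\log|\eps_\alpha|=N_\alpha$, positive on $M$. It has a simple pole at $\alpha$, a simple zero at $-\alpha$, and no other zero or pole. It satisfies $\eps_\alpha(-u)=\eps_{-\alpha}(u)=1/\eps_\alpha(u)$.

\begin{lem}\label{lem:eps}
The argument of $\eps_\alpha$ equals $\frac\pi2$ on $(\alpha,-\alpha)$, $-\frac\pi2$ on $(-\alpha,\alpha)$, and $\mp\pi J_j(\alpha)$ on $\pm A_j$. Moreover $\eps_\alpha(\beta)=-\eps_\beta(\alpha)$ for $\beta\in O\setminus\{\pm\alpha\}$.
\end{lem}

\begin{proof}
The argument is odd and jumps by $\pi$ at the pole, which gives its values on $O$. The imaginary part of the identity $\oint_{\partial\Omega}\log\eps_\alpha\,dJ_j=0$ then reads $-2\pi J_j(\alpha)-2\arg\eps_\alpha|_{A_j}=0$. The last claim follows from the values on $O$ and from \eqref{eq:sym}.
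\end{proof}

\paragraph{The form $\zeta$.}
\begin{lem}\label{lem:zeta}
There is a $\sigma$-invariant holomorphic $1$-form $\zeta$ on $\Omega$, without zeros, such that $\omega_0=\Theta(J)^2\zeta$ is real and $\Res_\alpha(\eps_\alpha\zeta)=i$ for every $\alpha\in O$.
\end{lem}

\begin{proof}
The function $F_t=\Theta(J+t)\Theta(J-t)/\Theta(J)^2$ is real by \eqref{eq:phase}, and it is $\sigma$-invariant. It therefore descends to $\Sigma/\sigma$, where its divisor is $\bar D_t-\bar D_0$; the bar denotes the image of a divisor.

By Lemma~\ref{lem:theta}, the smooth map $t\mapsto\RR F_t$ from $\RR^g/\ZZ^g$ to a projective space has finite fibres. So the $F_t$ span a space of dimension at least $g+1$. As $\bar D_0$ has degree $2g$ and $\Sigma/\sigma$ has genus $g+1$, the Riemann--Roch theorem shows that $\bar D_0$ is canonical. Pulling back, we get a $\sigma$-invariant holomorphic form $\omega_0$ on $\Sigma$ with divisor $D_0+\sigma D_0=2D_0$. This divisor is invariant under reflection, so we may take $\omega_0$ real. Put $\zeta=\omega_0/\Theta(J)^2$.

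The number $R(\alpha)=\Res_\alpha(\eps_\alpha\zeta)$ is imaginary and non-zero. For $\beta\neq\pm\alpha$, the form
\[
\Theta\big(J-J(\alpha)-J(\beta)\big)\,\Theta(J)\,\eps_\alpha\eps_\beta\,\zeta
\]
is real, by \eqref{eq:phase} and Lemma~\ref{lem:eps}. Its only poles on $\Sigma$ are $\alpha$ and $\beta$. The residue theorem gives $\eps_\beta(\alpha)R(\alpha)+\eps_\alpha(\beta)R(\beta)=0$, that is, $R(\alpha)=R(\beta)$. It remains to multiply $\zeta$ by a real constant.
\end{proof}

The following converse is needed only in Section~\ref{sec:per}.

\begin{lem}\label{lem:inverse}
Let $D$ be a standard divisor such that $D+\sigma D$ is the divisor of a holomorphic form $\omega$ on $\Sigma$. Then $D=D_t$ for some $t\in\RR^g$.
\end{lem}

\begin{proof}
We may take $\omega$ real. The harmonic function $\Im\int\omega$ is single-valued on $\Omega$ and constant on each circle. By Hopf's lemma, $\omega$ has no zero on a circle where this function is maximal or minimal. These two circles are therefore $O$ and $M$, and $\omega$ has the same sign on both when they are oriented counterclockwise. The same holds for $\omega_0$. Hence $\omega/\omega_0$ has the same sign on $O$ and on $M$.

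Take a harmonic function on $\Sigma$ with logarithmic singularities given by $D-D_0$. It is invariant under reflection, and has zero flux around each hole of $\Omega$. So it equals $\log|F|$, where $F$ is meromorphic on $\Omega$ with divisor $D-D_0$, positive on $O$, and has locally constant argument modulo $\pi$ on $\partial\Omega$.

By Lemma~\ref{lem:const}(a), $F(u)F(-u)$ is a real multiple of $\omega/\omega_0$. It is positive on $O$, hence on $M$, so $F$ is real on $M$. It is real on $A_j$, so the arguments of $F$ on $\pm A_j$ can be written $\mp\pi t_j$ modulo $\pi$. Then $F\,\Theta(J)/\Theta(J+t)$ is real and has divisor $D-D_t$. By Lemma~\ref{lem:const}(b), $D=D_t$.
\end{proof}

\section{Massive Laplacian on isoradial graphs}\label{sec:lap}

\subsection{Definitions}

Fix $\Gs$, a base vertex $x_0\in\Vs$, and $(\Omega,t)$. Since $J$ is odd on $O$, the vector $t_v=t-\sum_{\alpha\in S(x_0,v)}J(\alpha)$ satisfies $t_{v+\alpha}=t_v-J(\alpha)$ along every step. The \emph{exponential function} is
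\[
\psi_x(u)=\frac{\Theta(J(u)+t_x)}{\phi(x)}\prod_{\alpha\in S(x_0,x)}\eps_\alpha(u),\qquad x\in\Vs,
\]
with $\phi$ as in \eqref{eq:rho}. It is positive on $M$. Since each $N_\alpha$ is odd, $\langle\log\psi_x\rangle=0$.

By \eqref{eq:phase} and Lemma~\ref{lem:eps}, the argument of $\psi_x$ modulo $\pi$ on $\partial\Omega$ does not depend on $x$. So each ratio $\psi_y/\psi_x$ is real. For an edge from $x$ to $y=x+\alpha+\beta$, its divisor on $\Sigma$ is
\begin{equation}\label{eq:div}
\dv(\psi_y/\psi_x)=D_{t_y}-D_{t_x}+(-\alpha)+(-\beta)-(\alpha)-(\beta).
\end{equation}

\begin{defi}
The operator $\Delta^{\Omega,t}$ has the conductances \eqref{eq:rho} and the masses
\begin{equation}\label{eq:mass}
m^2(x)=\sum_{y\sim x}\rho(xy)\big(\langle\psi_y/\psi_x\rangle-1\big).
\end{equation}
\end{defi}

The conductances are positive. They are symmetric in $x$ and $y$, because $|\eps_\alpha(\beta)|=|\eps_\beta(\alpha)|=|\eps_{-\alpha}(-\beta)|$. By \eqref{eq:div}, $\psi_y/\psi_x$ is not constant on $M$. Jensen's inequality thus gives $\langle\psi_y/\psi_x\rangle>1$, so the masses are positive.

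\subsection{Exponential functions are massive harmonic}

\begin{prop}\label{prop:harm}
For every $u$, we have $\Delta^{\Omega,t}\psi(u)=0$. Conversely, any linear relation between $\psi_x$ and the $\psi_y$, $y\sim x$, that holds for all $u$ is a multiple of the row $x$ of $\Delta^{\Omega,t}$.
\end{prop}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be the steps leaving $x$, in counterclockwise order, and let $x_j=x+\alpha_j+\alpha_{j+1}$. Consider the meromorphic function $F=\sum_j\rho(xx_j)\psi_{x_j}/\psi_x$ on $\Sigma$. Its $j$-th term is
\[
\frac{\phi(x)^2}{\Theta(J(u)+t_x)}\cdot
\frac{\Theta\big(J(u)+t_x-J(\alpha_j)-J(\alpha_{j+1})\big)\,\eps_{\alpha_j}(u)\,\eps_{\alpha_{j+1}}(u)}
{\Theta(t_{x+\alpha_j})\,\Theta(t_{x+\alpha_{j+1}})\,|\eps_{\alpha_j}(\alpha_{j+1})|}.
\]
Only the terms $j$ and $j-1$ have a pole at $\alpha_j$. By Lemma~\ref{lem:eps}, their second factors are equivalent there to $-i\eps_{\alpha_j}(u)/\Theta(t_{x+\alpha_j})$ and to $+i\eps_{\alpha_j}(u)/\Theta(t_{x+\alpha_j})$. These poles cancel, so the poles of $F$ are bounded by $D_{t_x}$. By Lemma~\ref{lem:const}(b), $F$ is constant, and therefore $F=\langle F\rangle=d(x)$.

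In any other relation the poles at each $\alpha_j$ must cancel too. This forces the coefficients of the $\psi_{x_j}$ to be proportional to the $\rho(xx_j)$.
\end{proof}

\begin{rem}\label{rem:g0}
Let $g=0$ and $r=e^{-\pi K'/K}$, where $K,K'$ are the quarter periods of modulus $k$, and $k'=\sqrt{1-k^2}$. Write $u=e^{i\pi v/2K}$ and $\alpha=e^{i\pi a/2K}$. Then
\[
\eps_\alpha(u)=\frac{i}{\sqrt{k'}\,\jsc(\frac{v-a}2|k)},\qquad \zeta=\frac{\sqrt{k'}}2\,dv,\qquad \rho(e)=\sqrt{k'}\,\jsc\big(\tfrac{2K}\pi\theta_e\big|k\big).
\]
The $\psi_x$ are the exponential functions of \cite{BdTR}. So $\Delta^{\Omega,t}=\sqrt{k'}\,\Delta^{m(k)}$, and \eqref{eq:main} is the formula proved there.
\end{rem}

\section{Massive Green function on isoradial graphs}\label{sec:green}

\subsection{Definition}

The Green function $G$ is the increasing limit of the inverses of the finite principal submatrices of $\Delta$. Suppose the masses are positive. By the maximum principle, $G(\cdot,y)$ is the smallest non-negative solution of $\Delta f=\delta_y$. It is positive and bounded by $1/m^2(y)$. Moreover,
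\begin{equation}\label{eq:hbound}
G(x,y)\le G(y,y)\,h(x)/h(y)\qquad\text{whenever }h>0\text{ and }\Delta h=0.
\end{equation}

\subsection{Local formula for the massive Green function}

For $x,y\in\Vs$, set
\[
\omega_{x,y}=\psi_x(u)\,\psi_y(-u)\,\zeta=\frac{\Theta(J+t_x)\,\Theta(J-t_y)}{\phi(x)\phi(y)}\prod_{\alpha\in S(y,x)}\eps_\alpha\;\zeta .
\]
This form is real, and its poles are the points of $S(y,x)$. For $s\in O$ not a pole, put
\[
\Gamma_s(x,y)=\frac1\pi\Im\int_s^M\omega_{x,y}.
\]
Because $\omega_{x,y}$ is real, this depends neither on the path in $\Omega$ nor on its endpoint in $M$. It is locally constant in $s$. When $s$ passes a simple pole counterclockwise, it increases by the residue. Let $\Gamma(x,y)$ be its value for $s\notin I(y,x)$. If $x\ne y$, the direction of $x-y$ lies in $I(y,x)$, so $s=\frac{y-x}{|y-x|}$ is allowed. Thus Theorem~\ref{thm:1} follows from the next statement.

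\begin{thm}\label{thm:green}
We have $G^{\Omega,t}=\Gamma$. There are $c,C>0$, depending only on $\Omega$, such that
\begin{equation}\label{eq:decay}
0<\Gamma(x,y)\le\Gamma(y,y)\min_{p\in M}\frac{\psi_x(p)}{\psi_y(p)}\le Ce^{-c|x-y|}.
\end{equation}
\end{thm}

The last inequality rests on the following estimate, in which $|\cdot|$ is the Euclidean norm.

\begin{lem}\label{lem:rate}
There is $c>0$, depending only on $\Omega$, with the following property. If $\alpha_1,\dots,\alpha_n$ lie in a half-circle and $N=\sum_jN_{\alpha_j}$, then $\min_MN\le-c\,|\alpha_1+\dots+\alpha_n|$.
\end{lem}

\begin{proof}
Let $p\in M$. The form $\partial N_p$ has two simple poles on $\Sigma$, hence $4g+2$ zeros. Each of the $2g+1$ circles other than $M$ carries at least two of them, at the extrema of $N_p$ along that circle. So $N_p|_O$ has exactly two critical points. Being odd, it has exactly two zeros $\pm a(p)$, both simple; let $a(p)$ be the one where it increases.

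The map $a:M\to O$ is continuous and odd, hence onto. By compactness there is $c_1>0$ with
\[
N_p(a(p)e^{i\varphi})\ge c_1\sin\varphi\qquad(p\in M,\ 0\le\varphi\le\pi).
\]
Write $\alpha_j=a_0e^{i\varphi_j}$ with $\varphi_j\in[0,\pi]$, and put $X=\sum\cos\varphi_j$ and $Y=\sum\sin\varphi_j$. By \eqref{eq:sym}, $N(p)=\sum_jN_p(\alpha_j)$. Choosing $p$ with $a(p)=a_0$ gives $N(p)\ge c_1Y$.

Next choose $p'$ with $a(p')=-ia_0$, so that $\lambda=N_{p'}(a_0)\ge c_1$. The function $N_{p'}(a_0e^{i\varphi})-\lambda\cos\varphi$ vanishes at $0$ and $\pi$, and has uniformly bounded derivative. Its modulus is thus at most $C_1\sin\varphi$, and $|N(p')|\ge c_1|X|-C_1Y$. The two bounds give $\max_M|N|\ge c\,|X+iY|$. Since $N$ is odd, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Write $\Delta=\Delta^{\Omega,t}$ and fix $y$. By Proposition~\ref{prop:harm}, $\Gamma_s(\cdot,y)$ is massive harmonic at $x$ whenever it is defined at $x$ and its neighbors.

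\emph{Step 1: $\Delta\Gamma(\cdot,y)$ vanishes at $x\ne y$.}
Pick $\gamma\in S(y,x)$ and let $s=-\gamma$. An arc $I$ containing $\gamma$ does not contain $s$, so $s\notin I(y,x)$. Let $x'=x+\alpha+\beta$ be a neighbor of $x$, labelled so that $\alpha\ne s$. Then $\gamma\in S(y,x+\alpha)$. If $\beta\ne s$, then $\gamma\in S(y,x')$ as well. If $\beta=s$, then $S(y,x')\subset S(y,x+\alpha)$. In both cases $s\notin I(y,x')$. So $\Gamma(\cdot,y)=\Gamma_s(\cdot,y)$ at $x$ and at all its neighbors.

\emph{Step 2: $\Delta\Gamma(\cdot,y)$ equals $1$ at $y$.}
Let $y'=y+\alpha+\beta$ be a neighbor of $y$, with $\beta\in(\alpha,-\alpha)$, and take $s\in(\alpha,\beta)$. Then $\Gamma=\Gamma_s$ at $y$ and at its other neighbors, whereas $\Gamma(y',y)=\Gamma_s(y',y)-\Res_\alpha\omega_{y',y}$. By Lemmas~\ref{lem:eps} and~\ref{lem:zeta}, the value of $\Delta\Gamma(\cdot,y)$ at $y$ is therefore
\[
\rho(yy')\Res_\alpha\omega_{y',y}=\rho(yy')\,\frac{\Theta(t_{y+\beta})\,\Theta(t_{y+\alpha})}{\phi(y)\phi(y')}\;\eps_\beta(\alpha)\cdot i=1.
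\]

\emph{Step 3: $\Gamma=G$ if the steps of $\GR$ take finitely many values.}
We first show that for each $\delta>0$,
\begin{equation}\label{eq:subexp}
|\Gamma(x,y)|\le C_\delta\,e^{2\delta n},\qquad n=\#S(y,x).
\end{equation}
Fix a set $S$ of step values contained in an open half-circle $(a,-a)$; there are finitely many such sets. For a probability vector $\nu$ on $S$, let $N_\nu=\sum_\alpha\nu_\alpha N_\alpha$. This function is odd, so $N_\nu(p)\le0$ at some $p\in M$.

The component of $p$ in $\{u\in\Omega:N_\nu(u)<\delta\}$ contains a point $-\alpha$, $\alpha\in S$, at which $N_\nu=-\infty$. Otherwise, by reflection, the non-constant harmonic function $N_\nu$ would have a local minimum on $\Sigma$. Hence there is a smooth path from a point of $(-a,a)$ to $p$, avoiding $\pm S$, along which $N_\nu<\delta$. Along the same path, $N_{\nu'}<2\delta$ for all $\nu'$ close to $\nu$. By compactness, finitely many paths suffice for all $\nu$.

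Now take for $\nu$ the frequencies of the steps in $S(y,x)$, and compute $\Gamma(x,y)$ along the corresponding path. The product of the $\eps_\alpha$ has modulus $e^{nN_\nu}$. The other factors are bounded, since $t_x,t_y$ lie in a compact torus. This proves \eqref{eq:subexp}.

The ratio $m^2(x)/d(x)$ is a continuous positive function of $t_x$ for each of the finitely many configurations around $x$. So it is at least some $\kappa>0$. By Steps 1 and 2, $h=\Gamma(\cdot,y)-G(\cdot,y)$ is massive harmonic, and hence $|h(x)|\le(1-\kappa)\max_{x'\sim x}|h(x')|$. Iterating this and using \eqref{eq:subexp} with $\delta$ small gives $h=0$.

\emph{Step 4: the general case.}
Take a shortest path from $y$ to $x$, with steps in $(a,-a)$. Repeat it periodically in both directions, and translate the resulting line by all integer multiples of $a$. This gives a rhombus tiling with finitely many step values. Take $y$ as its base vertex, with parameter $t_y$.

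The quantities $\Gamma(x,y)$, $\Gamma(y,y)$ and $\psi_x/\psi_y$ are the same on this tiling as on $\Gs$. So Step 3 and \eqref{eq:hbound}, with $h=\psi(p)$, give the first two inequalities of \eqref{eq:decay}. The third follows from Lemma~\ref{lem:rate}, since $\Gamma(y,y)$ and the theta factors are bounded above and below uniformly in $t_x,t_y$.

On $\Gs$, the function $\Gamma(\cdot,y)$ is thus a positive solution of $\Delta f=\delta_y$ tending to $0$ at infinity. Then $\Gamma(\cdot,y)-G(\cdot,y)$ is non-negative, massive harmonic, and tends to $0$. It vanishes by the maximum principle.
\end{proof}

\section{The case of periodic isoradial graphs}\label{sec:per}

In this section $\Gs$ and $\Delta$ are as in Theorem~\ref{thm:2}. Let $\Lambda\simeq\ZZ^2$ be the lattice of periods, and let $\wedge$ denote the determinant, normalized on $\Lambda$.

\subsection{Train-tracks on the torus}

We use the following facts from \cite{KS} and \cite[\S5.1]{BdTR}. An oriented train-track $T$ of $\Gs/\Lambda$ is a simple closed curve with primitive class $[T]\in\Lambda$. Let $\alpha_T$ be the step crossing it from right to left, so that $\alpha_{-T}=-\alpha_T$. Tracks with parallel classes do not cross. For all other pairs,
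\begin{equation}\label{eq:order}
\operatorname{sign}(\alpha_T\wedge\alpha_{T'})=\operatorname{sign}([T]\wedge[T']).
\end{equation}
Conversely, any unit vectors $\alpha_T=-\alpha_{-T}$ satisfying \eqref{eq:order} define a periodic isoradial embedding of $\Gs$. The \emph{class} of a step is that of the track it crosses from right to left.

By Lemma~\ref{lem:half}, a shortest path crosses each track in one direction only. The distance in $\GR$ between two vertices is therefore the sum, over unoriented tracks, of the absolute values of the algebraic crossing numbers. In particular, the distance from $v$ to $v+\lambda$ is $\|\lambda\|=\sum_T|[T]\wedge\lambda|$. The set
\[
\mathcal N=\{h\in\Lambda\otimes\RR:\ 2\lambda\wedge h\le\|\lambda\|\text{ for all }\lambda\in\Lambda\}
\]
is the Minkowski sum of the segments $[-\frac12[T],\frac12[T]]$. It has one side $L_\nu=\{2\nu\wedge h=\|\nu\|\}$ for each class $\nu$ of oriented tracks. The lattice length of $L_\nu$ is the number of tracks of class $\nu$.

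\subsection{The characteristic polynomial}

For a character $\chi=(z,w)$ of $\Lambda$, let $\Delta(\chi)$ be the restriction of $\Delta$ to functions with $f(x+\lambda)=\chi(\lambda)f(x)$. Let $P(\chi)$ be its determinant and $Q(\chi)$ its adjugate. Extend $Q$ to $\Vs\times\Vs$ by $Q_{x+\lambda,y+\lambda'}=\chi(\lambda-\lambda')Q_{x,y}$. Symmetry of $\Delta$ gives $P(\chi^{-1})=P(\chi)$ and $Q_{x,y}(\chi^{-1})=Q_{y,x}(\chi)$.

It is useful to regard the coefficients $a_{xy}=\Delta(x,y)$, for $y=x$ or $y\sim x$, as independent periodic variables indexed by ordered pairs. Then
\begin{equation}\label{eq:QdP}
Q_{y,x}=\partial P/\partial a_{xy}.
\end{equation}
The next lemma is the analogue of known results on dimers and massless networks \cite{GK,Geo}.

\begin{lem}\label{lem:side}
The Newton polygon of $P$ is $\mathcal N$. The terms of $P$ on the side $L_\nu$ add up to
\[
P_\nu=\mu_\nu\prod_{[T]=\nu}\big(\chi(\nu)-\kappa_T\big).
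\]
Here $\mu_\nu$ is a signed Laurent monomial in $\chi$ and the off-diagonal $a_{xy}$, and $\kappa_T$ is a signed Laurent monomial in the off-diagonal $a_{xy}$. The exponent of $a_{xy}$ in $\kappa_T$ is $\pm1$ if the edge from $x$ to $y$ crosses $T$ from right to left, and $0$ otherwise. For symmetric coefficients, $\kappa_{-T}=\kappa_T$.
\end{lem}

\begin{proof}
The terms of $P$ are indexed by the $\Lambda$-equivariant bijections $\tau$ of $\Vs$ with $\tau(x)=x$ or $\tau(x)\sim x$. The exponent of the term $\tau$ is $[\tau]=\sum_{x\in\Vs/\Lambda}(\tau(x)-x)$. Discarding fixed points and transpositions, $\tau$ is a family of disjoint directed paths and cycles in the plane.

Define $H$ on $\Vs^*$ so that it increases by $2$ when one of these is crossed from right to left. At $x\in\Vs$, let $H(x)$ be the mean of the one or two values taken around $x$. Along a step at $x$, the function $H$ changes by $\pm1$ if $x$ lies on a path or cycle, and by $0$ otherwise. Also $H(v-\lambda)-H(v)=2\lambda\wedge[\tau]$. Hence $[\tau]\in\mathcal N$.

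Suppose that $[\tau]\in L_\nu$. Let $v\to v'$ be a step whose class $\nu'$ satisfies $\nu\wedge\nu'>0$. The distance from $v'$ to $v-\nu$ is $\|\nu\|-1$, while $H(v-\nu)-H(v)=\|\nu\|$. So $H(v')-H(v)=1$. This determines the increments of $H$ across all tracks not parallel to $\nu$. Every vertex is adjacent to such a track, so all increments are $\pm1$, and $H$ determines $\tau$. Going around the rhombi of a track $T$ of class $\nu$, we see that all steps across $T$ have the same increment $c_T=\pm1$.

Conversely, choose the signs $c_T$ freely. They define a function $H$. By \eqref{eq:order}, the steps leaving a vertex $x$ come in the following counterclockwise order: those of class $\nu$, those with $\nu\wedge\nu'>0$, those of class $-\nu$, and those with $\nu\wedge\nu'<0$. Consecutive steps belong to crossing tracks and are less than $\pi$ apart. So the second and fourth groups are non-empty, and the other two have at most one element each.

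Around $x$, the increments therefore change exactly once from $-1$ to $+1$, and once back. The rhombus of the first change gives $\tau(x)$, and that of the second gives $\tau^{-1}(x)$. Thus the terms on $L_\nu$ correspond bijectively to the choices of signs.

The vertex $\tau(x)$ depends on the signs only if $x$ has a step of class $\nu$, across a track $T$ say. In that case $c_T$ selects one of the two rhombi adjacent to this step. Changing $c_T$ thus exchanges the two alternating families of edges crossing $T$. It composes $\tau$ with a cycle whose length depends only on $T$, and it shifts $[\tau]$ by $\pm\nu$. This gives the product formula, and shows that both ends of $L_\nu$ occur in $P$. The last claim follows by replacing $\tau$ with $\tau^{-1}$.
\end{proof}

\subsection{The spectral curve}

Let $\mathcal C$ be the closure of $\{P=0\}$ in the toric surface of $\mathcal N$. By \cite[Theorem~1.4]{Ken19}, $\mathcal C$ is a simple Harnack curve. We use the following properties of such curves \cite{MR,KO}.
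\begin{itemize}
\item $\mathcal C$ is irreducible, and smooth except for isolated real nodes in $(\RR^*)^2$.
\item One real oval $O$ contains all points at infinity. It meets the toric divisors on disjoint arcs, in the cyclic order of the sides of $\mathcal N$.
\item The other real components, called \emph{compact}, are ovals or nodes. Their number is the number of interior lattice points of $\mathcal N$.
\end{itemize}
In particular, the normalization $\Sigma$ of $\mathcal C$ is cut by its real ovals into two planar halves. The involution $\sigma(\chi)=\chi^{-1}$ has no fixed point on $\mathcal C$. Indeed, it exchanges opposite toric divisors, and $\Delta(\chi)$ is positive definite for unitary $\chi$.

The corank of $\Delta(\chi)$ is at most the multiplicity of $\mathcal C$ at $\chi$. Call a compact component \emph{twisted} if it is a node at which the corank is $2$, or an oval along which the real line bundle $\ker\Delta(\chi)$ is not orientable.

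\begin{lem}\label{lem:twist}
Exactly one compact component is not twisted. It is an oval $M$, and $\sigma M=M$.
\end{lem}

\begin{proof}
For the elliptic weights there is a single compact oval, and all nodes have corank $2$ \cite[\S5.3.1 and \S5.4]{BdTR}. The oval is not twisted, since it carries the positive solutions $\psi(p)$. The set of admissible weights is convex. So it suffices to show that the number of untwisted components is locally constant.

Perturb the weights slightly. The new real curve has one oval near each old oval, at most one component near each old node, and nothing else. The total number of components is fixed, so each node gives exactly one. An oval keeps its type, by continuity. Near a node of corank $1$, the kernel bundle extends over a disc, so the new component is not twisted.

Near a node of corank $2$, a Schur complement reduces $\Delta(\chi)$ to a real $2\times2$ matrix vanishing at the node. Write it as $\xi\mapsto Z\xi+W\bar\xi$ on $\CC$, with determinant $|Z|^2-|W|^2$. This determinant has a definite Hessian, which we make positive by changing the sign of a row if needed. Then $Z$ is a local coordinate on $(\RR^*)^2$, and $W$ is a strict contraction as a function of $Z$. Both facts survive the perturbation.

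If now $W(0)=0$, the new component is the point $Z=0$, which has corank $2$. Otherwise $\{|Z|=|W|\}$ is an oval around $Z=0$, inside which $W\ne0$. On this oval the kernel is given by $\xi/\bar\xi=-W/Z$. The right side has winding number $\pm1$, so the kernel bundle is not orientable. In both cases the new component is twisted.

Finally, $\Delta(\chi^{-1})$ is the transpose of $\Delta(\chi)$. Along an oval, $Q$ is a nowhere vanishing section of the tensor product of their kernels. Hence $\sigma$ preserves the type of a component. The untwisted component is therefore invariant, and it is not a point because $\sigma$ is free.
\end{proof}

By Lemma~\ref{lem:side}, the points at infinity of $\mathcal C$ are the points $p_T=\{\chi(\nu)=\kappa_T\}$ on the divisors of the sides $L_\nu$. They satisfy $p_{-T}=\sigma p_T$. Consider the forms
\[
\tilde\omega_{x,y}=Q_{x,y}\,\eta,\qquad \eta=\frac{dz}{zw\,\partial_wP}.
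\]

\begin{lem}\label{lem:infty}
The form $\tilde\omega_{x,x}$ is regular at all points at infinity. If the edge from $x$ to $y$ crosses $T$ and $T'$ from right to left, then the poles at infinity of $\tilde\omega_{y,x}$ are exactly $p_T$ and $p_{T'}$, and both are simple.
\end{lem}

\begin{proof}
Let $p$ correspond to a root $\kappa$ of $P_\nu$ of multiplicity $\ell$. Use the coordinates $\xi=\chi(\nu)-\kappa$ and $s$, where $s$ is a monomial vanishing simply on the toric divisor. Divide $P$ and $Q$ by a common monomial. By \eqref{eq:QdP},
\[
P=P_\nu+O(s),\qquad Q_{y,x}=\partial P_\nu/\partial a_{xy}+O(s).
\]
On $\mathcal C$, the function $s$ vanishes at $p$ to order $\ell$. Up to a unit, $\eta=d\xi/(s\,\partial_sP)=-ds/(s\,\partial_\xi P)$. Since $\mathcal C$ is smooth at $p$, this form has a pole of order $\ell$. If $\ell\ge2$, then $\xi$ is a local coordinate on $\mathcal C$.

By Lemma~\ref{lem:side}, $\partial P_\nu/\partial a_{xy}$ is divisible by $\xi^\ell$, unless $x\neq y$ and $p\in\{p_T,p_{T'}\}$. In that case $a_{xy}$ occurs in exactly one of the $\ell$ vanishing factors, because $[T]\ne[T']$. The order in $\xi$ is then exactly $\ell-1$.
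\end{proof}

\subsection{Recovering the operator from its spectral curve}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
\emph{The domain and the embedding.}
The involution $\sigma$ acts freely on $O$, so it preserves its orientation, and hence each half of $\Sigma$. Choose the half whose boundary orientation on $O$ follows the counterclockwise order of the classes $\nu$. By Koebe's theorem, this half is conformally a circle domain, unique up to M\"obius maps. So $\sigma$ is a M\"obius involution, which we normalize to $u\mapsto-u$.

The invariant circles $O$ and $M$ are then centered at $0$, and we take $O$ to be the outer one, with radius $1$. The other circles are exchanged in pairs. We obtain a domain $\Omega$ as in Section~\ref{sec:prym}, whose circles $\pm A_j$ are the twisted ovals. The points $p_T\in O$ satisfy \eqref{eq:order} and $p_{-T}=-p_T$. We give $\Gs$ the isoradial embedding with $\alpha_T=p_T$.

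\emph{The divisors.}
On $\Sigma$, the matrix $Q$ has rank one. By Lemma~\ref{lem:infty}, none of its rows or columns vanishes identically. Let $(f_x)$ be a column. It solves $\Delta f=0$, and $Q_{x,y}$ is proportional to $f_x\cdot(f_y\circ\sigma)$.

Away from the points at infinity, define the effective divisor $\mathcal D_x=\dv f_x-\min_{x'}\dv f_{x'}$. On this part of $\Sigma$,
\[
\dv\tilde\omega_{x,y}=\mathcal D_x+\sigma\mathcal D_y+R,\qquad R=\min_{x',y'}\dv\tilde\omega_{x',y'}.
\]
The form $\eta$ is regular at smooth points of $\mathcal C$, and has simple poles above the nodes. By Lemma~\ref{lem:twist}, $Q$ vanishes at every node. Hence $R\ge0$. With Lemma~\ref{lem:infty}, this shows that $\tilde\omega_{x,x}$ is holomorphic on $\Sigma$. It thus has exactly $4g$ zeros.

The divisor $\mathcal D_x$ meets each twisted oval, since otherwise $(f_{x'}/f_x)_{x'}$ would orient the kernel bundle there. This accounts for all $4g$ zeros. So $\mathcal D_x$ is standard, and $\dv\tilde\omega_{x,x}=\mathcal D_x+\sigma\mathcal D_x$ on all of $\Sigma$. By Lemma~\ref{lem:inverse}, $\mathcal D_{x_0}=D_t$ for some $t$.

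For an edge from $x$ to $y=x+\alpha+\beta$, we have $f_y/f_x=\tilde\omega_{y,x}/\tilde\omega_{x,x}=\tilde\omega_{y,y}/\tilde\omega_{x,y}$. Lemma~\ref{lem:infty} then gives
\[
\dv(f_y/f_x)=\mathcal D_y-\mathcal D_x+(-\alpha)+(-\beta)-(\alpha)-(\beta).
\]

\emph{The gauge.}
Suppose that $\mathcal D_x=D_{t_x}$. By \eqref{eq:div}, the quotient of $f_y/f_x$ by $\psi_y/\psi_x$ has divisor $\mathcal D_y-D_{t_y}$. By Lemma~\ref{lem:const}(b) it is a non-zero real constant, and $\mathcal D_y=D_{t_y}$. By induction there is $c:\Vs\to\RR^*$ such that $f_x/f_{x_0}=c(x)\psi_x/\psi_{x_0}$ for all $x$.

The symmetric operator $c\Delta c$ therefore annihilates every $\psi(u)$. By Proposition~\ref{prop:harm}, each of its rows is a multiple of the corresponding row of $\Delta^{\Omega,t}$. By symmetry and connectedness, the multiples are all equal. The diagonal entries show that their common value is positive, and the off-diagonal ones that $c$ has constant sign. After rescaling, $c>0$ and $c\Delta c=\Delta^{\Omega,t}$.

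Since $\mathcal D_x$ is periodic in $x$, so is $t_x$ modulo $\ZZ^g$, by Lemma~\ref{lem:theta}. Hence $\Delta^{\Omega,t}$ and $c$ are periodic. The relation between the Green functions follows by inverting finite principal submatrices.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{cor:patch}
Let $\Delta$ be any massive Laplacian on any isoradial graph, and let $F\subset\Vs$ be finite. Up to a positive gauge, the restriction of $\Delta$ to $F\times F$ is a principal submatrix of some $\Delta^{\Omega,t}$.
\end{cor}

\begin{proof}
Every finite simply connected piece of a rhombus tiling embeds in a periodic rhombus tiling \cite[Proposition~4.1]{dT}. Apply this to a piece containing $F$ and its neighbors. Choose a sublattice of periods that preserves $\Vs$ and for which the piece injects into the torus. Extend the weights periodically, with positive values elsewhere, and use Theorem~\ref{thm:2}.
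\end{proof}

\begin{cor}\label{cor:harnack}
Let $P(z,w)=P(z^{-1},w^{-1})$ define a simple Harnack curve, possibly singular, that avoids $\{|z|=|w|=1\}$. Up to the signs of $z$ and $w$, this curve is the spectral curve of a periodic operator $\Delta^{\Omega,t}$.
\end{cor}

\begin{proof}
As above, one half of the normalization is a circle domain with $\sigma(u)=-u$. The points $0$ and $\infty$ lie in different complementary discs, so this is a domain $\Omega$.

For each point at infinity $p$ on a side $L_\nu$, counted with multiplicity, take an oriented track $T$ of class $\nu$ with $\alpha_T=p$; the point $\sigma p$ corresponds to $-T$. Draw the tracks as generic straight lines on the torus. Their classes, one for each unoriented track, add up to $0$ modulo $2$, because the Newton polygon is centered at a lattice point. So the dual quadrangulation is bipartite. By \eqref{eq:order} it defines a periodic isoradial graph.

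For $\lambda\in\Lambda$, the functions $\chi(\lambda)$ and $\prod_{\alpha\in S(x,x+\lambda)}\eps_\alpha$ have the same divisor on $\Omega$. Their ratio is constant by Lemma~\ref{lem:const}(a), and equals $\pm1$ since $\sigma$ inverts both. After changing the signs of $z$ and $w$, the ratio is $1$. The product is then real on each $A_j$, so $t_x$ is periodic modulo $\ZZ^g$ by Lemma~\ref{lem:eps}.

Thus, for any $t$, the operator $\Delta^{\Omega,t}$ is periodic and $\psi_{x+\lambda}=\chi(\lambda)\psi_x$. Its spectral curve contains the given curve. Being irreducible, it equals it.
\end{proof}

\begin{rem}\label{rem:random}
Theorem~\ref{thm:2} fails for general non-periodic weights. An $n\times n$ box of $\ZZ^2$ has about $2n^2$ independent gauge invariants $\rho(xy)^2/(d(x)d(y))$. For $\Delta^{\Omega,t}$ they depend smoothly on $O(n+g)$ parameters. So if the conductances and masses are independent random variables with densities, then almost surely $\Delta$ is not gauge equivalent to any $\Delta^{\Omega,t}$.
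\end{rem}

\section{$Z$-invariance of the spanning forest model}\label{sec:Z}

Let $\Gs_Y$ have a vertex $x_*$ of degree $3$, with neighbors $x_1,x_2,x_3$. Let $\Gs_\triangle$ be obtained from it by the star-triangle transformation. Consider the part of each Laplacian formed by the star or the triangle and the masses of its vertices, and eliminate $x_*$ from the first. The Yang--Baxter equations of \cite[\S6.4.2]{BdTR} state that the two resulting $3\times3$ matrices have the same principal minors; their constant is $d(x_*)$. Both matrices are symmetric with negative off-diagonal entries. So $Z$-invariance is equivalent to
\begin{equation}\label{eq:schur}
\Delta_\triangle(x,y)=\Delta_Y(x,y)-\frac{\Delta_Y(x,x_*)\,\Delta_Y(x_*,y)}{d(x_*)}\qquad(x,y\ne x_*).
\end{equation}

\subsection{$Z$-invariance in higher genus}

\begin{prop}\label{prop:Z}
For every $(\Omega,t)$, with a base vertex other than $x_*$, the operators $\Delta^{\Omega,t}$ on $\Gs_Y$ and $\Gs_\triangle$ satisfy \eqref{eq:schur}.
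\end{prop}

\begin{proof}
The functions $\psi_x$ are the same on both graphs for $x\ne x_*$. The right side of \eqref{eq:schur} is a symmetric nearest-neighbor operator on $\Gs_\triangle$ that annihilates every $\psi(u)$. By Proposition~\ref{prop:harm} and symmetry, it is a constant multiple of $\Delta_\triangle$. A row far from $x_*$ shows that the constant is $1$.
\end{proof}

\subsection{Weights depending only on the angles}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Put $a=\rho+\mu$ and $\theta^*=\frac\pi2-\theta$. Consider a star with half-angles $\theta_1+\theta_2+\theta_3=\pi$, and write $\rho_i=\rho(\theta_i)$ and $d=\sum_ia(\theta_i)$. Equation~\eqref{eq:schur} reads
\[
\rho(\theta_1^*)=\rho_2\rho_3/d,\qquad a(\theta_2^*)+a(\theta_3^*)=a(\theta_1)-\rho_1^2/d.
\]
So $\rho(\theta)\rho(\theta^*)$ takes the same value at the three angles of any star. Any two angles with sum greater than $\frac\pi2$ belong to a star, so this function is constant. Rescale the weights to make it $1$. Then, for $x,y>0$ with $x+y<\frac\pi2$,
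\begin{equation}\label{eq:fe}
\sum_ia(\theta_i)=\rho_1\rho_2\rho_3,\qquad a(x+y)-a(x)-a(y)=\rho(x)\rho(y)\rho(x+y).
\end{equation}
The second equation has the form of the classical addition law for Jacobi's epsilon function. We solve it directly.

\emph{Regularity.}
The function $a$ is positive and superadditive. Hence it is increasing, and $a(y)/y$ has a finite limit $a_0$ as $y\to0$. At a point $x$ where $a$ is differentiable, \eqref{eq:fe} shows that $\rho(y)/y$ has a finite limit $c$. It follows that $a$ has the continuous right derivative $a_0+c\rho^2$ everywhere, so $a$ is $C^1$. Also $c>0$, because $a$ is not linear.

By \eqref{eq:fe}, $\rho(x)\rho(x+y)$ is as smooth in $x$ as $a$ is. So is
\[
\rho(x)^2=\frac{[\rho(x)\rho(x+y)]\,[\rho(x)\rho(x+2y)]}{\rho(x+y)\rho(x+2y)}.
\]
Since $a'=a_0+c\rho^2$, both functions are $C^\infty$ by induction.

\emph{The differential equation.}
Differentiate \eqref{eq:fe} in $x$, and put $x=\theta-h$, $y=2h$:
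\[
c\big(\rho(\theta+h)^2-\rho(\theta-h)^2\big)=\rho(2h)\,\partial_\theta\big[\rho(\theta+h)\rho(\theta-h)\big].
\]
At a point where $(\rho^2)'\ne0$, this shows that $\rho(2h)=2ch(1+\kappa h^2+o(h^2))$ for some $\kappa$. At any $\theta$, the terms of order $h^3$ then give
\[
\tfrac16(\rho^2)'''=\kappa(\rho^2)'+(\rho\rho''-\rho'^2)'.
\]
Integrating once, $\rho\rho''-2\rho'^2+c_2\rho^2+2c_0=0$ for some constants $c_0,c_2$. This implies that $(\rho'^2-c_2\rho^2-c_0)/\rho^4$ is a constant $c_4$. Letting $\theta\to0$ gives $c_0=c^2$, and the symmetry $\rho(\theta^*)=1/\rho(\theta)$ gives $c_4=c_0$. Thus, for some real $b$,
\[
\rho'^2=c^2(1+2b\rho^2+\rho^4).
\]
Since $\rho$ goes from $0$ to $\infty$ on a bounded interval, $b>-1$ and $\rho'>0$.

\emph{Positivity of the masses.}
Write $\rho=\tan\varphi$, so that $\varphi'^2=c^2(1+\frac{b-1}2\sin^22\varphi)$. Suppose that $b<1$. Then $\varphi$ moves more slowly in $(\frac\pi6,\frac\pi3)$ than outside this interval, so $\varphi(\frac\pi3)<\frac\pi3$. By \eqref{eq:fe}, the mass at the center of the regular star is $\rho(\frac\pi3)^3-3\rho(\frac\pi3)$, which is then negative. Hence $b\ge1$, and $2b=k'+1/k'$ for some $k'\in(0,1]$.

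The solution of the differential equation that vanishes at $0$ and first blows up at $\frac\pi2$ is $\rho(\theta)=\sqrt{k'}\jsc(\frac{2K}\pi\theta|k)$. The weights of $\sqrt{k'}\,\Delta^{m(k)}$ have this conductance and satisfy \eqref{eq:fe}, by \cite{BdTR}. Finally, $\rho$ determines $a$. The second equation of \eqref{eq:fe} fixes it up to a linear function, and the first forces this function to vanish.
\end{proof}

\end{document}
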